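\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Alt}{\mathrm{Alt}}
\newcommand{\e}{\varepsilon}
\newcommand{\claim}{\smallskip\noindent{\bf Claim.} }
\newcommand{\remark}{\smallskip\noindent{\bf Remark.} }

\title{Reconstruction of Graphs with Many\\ Endvertices and of Sparse Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Kelly--Ulam conjecture asserts that a graph of order $n\ge3$ is
determined by its vertex-deleted subgraphs. Bryant showed in 1971 that the
subgraphs obtained by deleting endvertices need not suffice, however many
endvertices there are.

We show that a large enough proportion of endvertices does suffice: there is
$c>0$ such that every connected graph with at least $(1-c)n$ endvertices is
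determined by its endvertex-deleted subgraphs. We also prove, for an absolute
constant $C$, the Kelly--Ulam conjecture for all graphs with at most
$n+n/\log^Cn$ edges and for all graphs with a proper module of at least
$\log^Cn$ vertices. All these results come from one theorem on the
reconstruction of labelings of a graph up to its automorphisms.
\end{abstract}

\section{Introduction}

Our subject is the recovery of a finite simple graph from its subgraphs. The
\emph{cards} of a graph $G$ are the graphs $G-z$, $z\in V(G)$, taken up to
isomorphism, and the \emph{deck} is the multiset of all cards. We call $G$
\emph{reconstructible} if every graph with the same deck is isomorphic to
$G$. Kelly and Ulam conjectured that all graphs with at least three vertices
are reconstructible. For background see the survey of Bondy and
Hemminger~\cite{BH}.

An \emph{endvertex} is a vertex of degree $1$. The cards $G-z$ for which $z$
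is an endvertex form the \emph{endvertex deck}, and $G$ is
\emph{endvertex-reconstructible} if they determine it. The deck reveals the
degree of each deleted vertex, so such a graph is reconstructible.

Let $G$ be connected and not a tree. Its \emph{core} is its largest subgraph
of minimum degree at least $2$. The rest of $G$ consists of rooted trees, one
at each vertex of the core, which we call \emph{limbs}. The \emph{size} of a
limb is the number of its vertices other than the root. In any graph, a
\emph{module} is a set of vertices which all have the same neighbors outside
the set. It is \emph{proper} if it is not the whole vertex set.

Kelly~\cite{Kelly} reconstructed trees and disconnected graphs. Unicyclic
graphs were treated by Manvel~\cite{Manvel}, cacti by Geller and
Manvel~\cite{GM}, and separable graphs without endvertices by
Bondy~\cite{Bondy}. The case of graphs with endvertices is open. Harary and
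Palmer~\cite{HP} proved that trees are endvertex-reconstructible. The
conjecture that this extends to all graphs with sufficiently many endvertices
was disproved by Bryant~\cite{Bryant}; see Lauri~\cite{Lauri} for later work
on endvertex decks. For graphs with modules, Brignall, Georgiou and
Waters~\cite{BGW} reduced the Kelly--Ulam conjecture to two families, which
they left open. In one of them the modules can be arbitrarily large.

We take up three questions.
\begin{description}
\item[Section~\ref{ends}:] Does some proportion of endvertices, smaller than
$1$, make a connected graph endvertex-reconstructible?
\item[Section~\ref{sparse}:] By how much may the number of edges exceed the
order $n$ while reconstruction remains provable?
\item[Section~\ref{modules}:] How large can a proper module of a
non-reconstructible graph be?
\end{description}

The answer to the first question is yes. More precisely, there are constants
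$c,C>0$ such that a connected graph with a cycle is endvertex-reconstructible
if its core has at most $cn$ vertices, or if it has a limb of size at least
$\log^Cn$. The latter bound is best possible apart from the value of $C$. For
the second question we show that all graphs with at most $n+n/\log^Cn$ edges
are reconstructible. We know of no earlier result covering all graphs with
$n+\rho$ edges for unbounded $\rho$. For the third question we prove the bound
$\log^Cn$.

In each case the graph is viewed as a fixed graph $X$ with a tree or a module
placed at every vertex, and this placement has to be recovered up to
$\Aut(X)$. Section~\ref{tags} is devoted to that problem. It matters that the
group is the full automorphism group of a graph: for the alternating group of
degree $N$, the multiset with multiplicities $0,1,\dots,N-1$ cannot be
recovered.

\section{Further Notation and Tools}\label{tools}

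Logarithms are to base $2$ and $[k]=\{1,\dots,k\}$. Groups are finite and act
on the left. We write $\Gamma_A$ and $\Gamma_{(A)}$ for the setwise and the
pointwise stabilizer of a set $A$, and $\Gamma^A$ for the group induced on $A$
by $\Gamma_A$. A \emph{giant} is a symmetric or alternating group in its
natural action. We use the following facts, of which (G1) and (G4) depend on
the classification of finite simple groups.

\begin{description}
\item[(G1)] (Mar\'oti~\cite{Maroti}) A primitive group of degree $k$ which is
not a giant has order less than $50k^{\sqrt k}$.
\item[(G2)] (Scott~\cite{Scott}) A subdirect product of non-abelian simple
groups is a direct product of full diagonal subgroups.
\item[(G3)] (See~\cite[Theorem~5.2A]{DM}) Let $k\ge10$ and $1\le s\le k/4$. If
$J\le\Alt(k)$ has index less than $\binom ks$, then there is a $J$-invariant
set $T\subseteq[k]$ with $|T|<s$ and $\Alt([k]\setminus T)\le J$.
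\item[(G4)] (Babai's Unaffected Stabilizer Theorem~\cite{Babai}) Let $\phi$
map a permutation group $\Gamma$ onto $\Alt(k)$, where
$k>\max(8,2+\log n_0)$ and $n_0$ is the largest orbit length of $\Gamma$. If
$A$ is the set of points $z$ with $\phi(\Gamma_z)=\Alt(k)$, then
$\phi(\Gamma_{(A)})=\Alt(k)$.
\item[(G5)] Let $\phi$ map $\Gamma$ onto a non-abelian simple group $S$. Every
normal subgroup of $\Gamma$ has image $S$ or $1$. If two of them have image
$S$, then so does their intersection, which contains their commutator. Hence
there is a smallest normal subgroup with image $S$. If it acts non-trivially
on a $\Gamma$-set $A$, then $\phi$ factors through $\Gamma^A$.
\end{description}

Given an action of $\Gamma$, choose a maximal chain of block systems in every
orbit. The blocks, ordered by inclusion, are the nodes of a \emph{structure
forest}, whose leaves are the points. The stabilizer of an internal node $Y$
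induces a primitive group $P_Y$ on the children of $Y$. Pass down the forest
one level at a time, taking kernels. Each quotient is a subdirect product of
normal subgroups of the groups $P_Y$ on that level, which gives one more fact.

\begin{description}
\item[(G6)] Let $K$ be normal in $\Gamma$ and let $\mathcal Y$ be a
$\Gamma$-invariant set of nodes. The composition factors of $K^{\mathcal Y}$
form a submultiset of those of $\prod_YP_Y$. Here $Y$ runs over those proper
ancestors of members of $\mathcal Y$ whose children are not all fixed by $K$.
\end{description}

\begin{lemma}\label{few}
If a transitive group $\Gamma$ of degree $n$ maps onto a direct product of $m$
non-abelian simple groups, then $m=O(n^{2/3})$.
\end{lemma}

\begin{proof}
Let $\phi_1,\dots,\phi_m$ be the coordinate maps and let $K_j$ be the kernel
of $\Gamma$ on the $j$-th level of a structure forest. Fix $j$ and let $I$
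consist of those $i$ with $\phi_i(K_j)\ne1=\phi_i(K_{j+1})$. For a node $Y$ on
level $j$, let $K_Y$ be the kernel of $K_j$ on the children of $Y$. These
groups are normal in $K_j$, are conjugate in $\Gamma$, and intersect in
$K_{j+1}$. By (G5), for each $i\in I$ we have $\phi_i(K_Y)=1$ for some $Y$,
and hence for all $Y$.

As $K_j$ is normal in $\Gamma$, it maps onto the product of the simple groups
indexed by $I$. So does $K_j/K_Y$, which is a normal subgroup of $P_Y$. Thus
$|I|\le1$ if $P_Y$ is a giant, and $60^{|I|}\le50n^{\sqrt n}$ otherwise. There
are at most $\log n$ values of $j$.
\end{proof}

\section{Tagged Graphs}\label{tags}

Suppose that we are given a set of \emph{tags}. Each tag $\tau$ has a
\emph{height} $|\tau|\in\{0,1,\dots\}$, and there are finitely many tags of
each height. We are also given, for each $\tau$, a formal non-negative
combination $d\tau$ of tags of height $|\tau|-1$, which is non-zero if
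$|\tau|>0$. The main example is that of rooted trees, with $d\tau$ the sum of
the trees obtained by deleting a leaf.

A \emph{tagging} $x$ of a graph $X$ assigns a tag $x_z$ to each vertex $z$.
Two taggings are \emph{equivalent} if they differ by an automorphism of $X$.
The \emph{deck} of $x$ is the combination of equivalence classes obtained by
replacing $x_z$ with $dx_z$ and summing over $z$.

\begin{theorem}\label{main}
There is an absolute constant $M_0$ with the following property. Let $x,y$ be
inequivalent taggings of a graph $X$ of order $N$ which have the same deck.
Suppose that each of them gives positive height to at least two vertices. Then
\begin{enumerate}
\item[(i)] $x$ and $y$ use every tag equally often, and
$\prod_z(1+|x_z|)\le2|\Aut(X)|$;
\item[(ii)] for every $M\ge M_0$, fewer than $N2^{-M^{1/400}}$ vertices $z$
have $|x_z|=M$.
\end{enumerate}
In particular, $\sum_z|x_z|=O(N)$ and $\max_z|x_z|\le\max(M_0,\log^{400}N)$.
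\end{theorem}

Here is the plan of the proof of (ii). Many high tags force $\Aut(X)$ to be so
large that it acts as a giant on many families of small sets of vertices. Most
of these giants extend to full wreath products. A family on which such a
product acts behaves like a single vertex with a much higher tag. This lets us
raise the heights indefinitely, which is absurd.

\subsection{Systems}

We need a setting in which sets of vertices can take the place of vertices. A
\emph{system} consists of the following data.
\begin{itemize}
\item A vertex-colored graph $X$ of order $N$, with $\Gamma=\Aut(X)$, and a
$\Gamma$-invariant family $\Omega$ of disjoint non-empty vertex sets, called
\emph{sites}.
\item For each site $u$, a finite set of colorings of $u$, called
\emph{labels}. A label $\lambda$ has a height $|\lambda|$, and $d\lambda$ is a
non-negative combination of labels of $u$ of height $|\lambda|-1$ whose
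coefficients add up to $|\lambda|$. The group $\Gamma$ carries labels to
labels, preserves heights and commutes with $d$.
\item A non-zero $\Gamma$-invariant real combination $p$ of \emph{states},
where a state $x$ is a choice of one label $x_u$ for every site. The states
occurring in $p$ lie in at most two $\Gamma$-orbits and have the same total
height $H\ge1$. Moreover, $\widehat d\,p=0$.
\end{itemize}
In the last condition, combinations of states are identified with the tensor
product of the spaces spanned by the labels of the sites. For a linear map $f$
on labels, $f_u$ denotes its action on the factor $u$, and
$\widehat f=\sum_uf_u$. Note that $[\widehat f,\widehat g]=\widehat{[f,g]}$.
The coefficients of $p$ add up to zero because those of $\widehat d\,p$ do.

A \emph{type} is a $\Gamma$-orbit of labels. The system is \emph{balanced} if
all states in $p$ have the same multiset of types. The \emph{local group}
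$\Sigma_u$ consists of the elements of $\Gamma$ which fix all sites other than
$u$ pointwise. It is normal in $\Gamma_u$. The system is \emph{faithful above
$b$} if $d^{m-b}v\ne0$ whenever $v$ is a non-zero $\Sigma_u$-invariant
combination of labels of a site $u$, all of one type and of height $m\ge b$.
Finally, put
\[
F=\max_u|\Gamma^u:\Sigma_u^u|.
\]
Let $Y$ be a union of $a$ sites, and let $\Pi\le\Gamma_Y$ contain their local
groups. By first fixing each site of $Y$ and then correcting by the local
groups, we see that
\begin{equation}\label{index}
\big|\Pi:\langle\Pi_{(Y)},\ \Sigma_u\ (u\subseteq Y)\rangle\big|\le a!\,F^a.
\end{equation}

Our first lemma is a form of Kelly's Lemma~\cite{Kelly}. For a combination
$v=\sum_xv(x)x$ and a function $f$ on states, let
$\langle v,f\rangle=\sum_xv(x)f(x)$.

\begin{lemma}\label{kelly}
Let $v$ be a combination of labelings of some set of sites, all of total
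height $m$, with $\widehat d^{\,j}v=0$. Let $f$ depend only on the labels in a
set $A$ of sites, and let these have total height at most $m-j$ throughout the
support of $v$. Then $\langle v,f\rangle=0$.

In particular, a system is balanced if every label occurring in $p$ has height
less than $H$.
\end{lemma}

\begin{proof}
Let $s_\beta(\lambda)$ be the coefficient of $\beta$ in $\exp(d)\lambda$. Then
$\prod_us_{y_u}(x_u)$ is the coefficient of $y$ in $\exp(\widehat d\,)x$. If
$y$ has total height at most $m-j$, this function of $x$ is orthogonal to $v$.
The sum of $s_\beta$ over the labels $\beta$ of height $0$ is identically $1$.
Summing over such labels outside $A$, we find that $v$ is orthogonal to
$\prod_{u\in A}s_{y_u}$ for each labeling $y$ of $A$ of height at most $m-j$.
On the labelings of $A$ of height at most $m-j$, these products form a
unitriangular matrix, so they span all functions.

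For the last assertion, take $j=1$ and count the labels of a given type. This
count is constant on each of the two orbits and is orthogonal to $p$.
\end{proof}

Suppose that the system is balanced. The multiset of types of a state in
$\widehat d\,x$ tells us which type was lowered. So $\widehat{d\pi_\tau}\,p=0$,
where $\pi_\tau$ is the projection onto the labels of type $\tau$. Let $d_m$
be the part of $d$ that acts on labels of height $m$. Since
$[d_{|\tau|-j},d^j\pi_\tau]=d^{j+1}\pi_\tau$, we obtain
\begin{equation}\label{kill}
\widehat{d_m}\,p=0\quad\mbox{and}\quad\widehat{d^j\pi_\tau}\,p=0
\qquad\mbox{for all $m$, $\tau$ and $j\ge1$.}
\end{equation}

The next lemma is a weighted version of the counting bounds of
M\"uller~\cite{Muller} and of Alon, Caro, Krasikov and Roditty~\cite{ACKR}.

\begin{lemma}\label{count}
Let a balanced system be faithful above $b$, and let $x$ be a state in $p$.
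Then $x$ has labels of all heights from $b$ up to its largest one. Moreover,
for every $\Gamma$-invariant $O\subseteq\Omega$, the group induced on the
sites of $O$ satisfies
\[
2|\Gamma^O|\ge\prod_{u\in O}\big(1+\max(0,|x_u|-b)\big).
\]
\end{lemma}

\begin{proof}
Let $\tau$ be a type of height $b+k$, $k\ge1$. Let $A$ be a set of sites whose
labels in $x$ have height at least $|\tau|$. Let $p'$ be the part of $p$
formed by the states having the same types as $x$ on $A$. Each of these has
the same number $m$ of sites of type $\tau$ outside $A$. Let $\mathcal F$ be
the family of the resulting $m$-sets of sites. We show by induction on $m$
that $|\mathcal F|\ge(k+1)^m$.

Let $m\ge1$, let $T\in\mathcal F$ come from $x$, and let $f=d^j\pi_\tau$ with
$j\in[k]$. Applying $f$ inside $A$ cannot produce the types that $x$ has
there, so \eqref{kill} gives $\sum_{u\notin A}f_up'=0$. As $f^2=0$, it follows
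that
\[
m!\prod_{u\in T}f_u\,p'=\Big(-\sum_{u\notin A\cup T}f_u\Big)^mp'.
\]
Consider the part of $p'$ that agrees with $x$ outside $T$. It is non-zero,
has type $\tau$ on $T$, and is invariant under $\Sigma_u$ for all $u\in T$. By
faithfulness, and because a tensor product of injective maps is injective, the
left-hand side contains a state that agrees with $x$ outside $T$. On the
right, this state arises by lowering all sites of some $T_j\in\mathcal F$. So
the sites of $T_j$ have height $|\tau|-j$ in $x$. Taking $A=\emptyset$ proves
the first assertion.

The sets $T,T_1,\dots,T_k$ are disjoint, so $\mathcal F$ covers at least
$(k+1)m$ sites. Each of these lies in at least $(k+1)^{m-1}$ members of
$\mathcal F$, as we see by adding it to $A$ and using induction with a
suitable state. Double counting gives $|\mathcal F|\ge(k+1)^m$.

Now place the types that occur in $O$ one after another, in order of
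decreasing height, with $A$ the set of sites already filled. The product in
the lemma is thus a lower bound for the number of assignments of types to $O$
that occur in $p$. These assignments lie in two orbits of $\Gamma^O$.
\end{proof}

Put $\e=1/200$. An \emph{$r$-tower} is a balanced system, faithful above $0$,
in which all labels have height less than $2r$, at least a third of the labels
of each state in $p$ have height at least $r$, and
\[
\log F\le r^\e,\qquad|\Omega|\ge N2^{-r^\e}.
\]

\begin{lemma}\label{window}
Let a balanced system be faithful above $b$, and let a state $x$ in $p$ have
at least $N2^{-\mu}$ labels of height $M\ge2b$. Let $r\ge2$ be an integer with
$(2\mu+4)r\le M$ and $\max(\mu,\log F)\le r^\e$. Then there is an $r$-tower of
total height at most $H$.
\end{lemma}

\begin{proof}
Let $a_j$ count the labels of $x$ with height in $[jr,(j+1)r)$, and let
$j_0=\lfloor M/r\rfloor$. Take the largest $j\le j_0$ with $a_{j-1}\le2a_j$.
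Then $N\ge a_j\ge2^{j_0-j}a_{j_0}$, so $j_0-j\le\mu$. Hence $t=(j-1)r$ is at
least $M-(\mu+2)r\ge M/2\ge b$.

Let $\Omega'$ consist of the sites whose height in $x$ lies in $[t,t+2r)$.
Refine the coloring of $X$ by marking the vertices of these sites and by
coloring the other sites according to $x$. On $\Omega'$ keep only the labels
of height $m\in[t,t+2r)$. Give them the new height $m-t$, and multiply $d_m$
by $(m-t)/m$. Let $p'$ be the part of $p$ that agrees with $x$ outside
$\Omega'$. By balance, it uses only the labels that we kept.

For $t<m<t+2r$, applying $d_m$ outside $\Omega'$ cannot produce the labels of
$x$. So \eqref{kill} implies that the new operator annihilates $p'$. An
element of $\Gamma$ taking one state of $p'$ to another preserves the refined
coloring, so $p'$ involves at most two orbits of the new group. We have
obtained a system.

Its local groups contain the old ones and its types refine the old ones. Hence
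it is faithful above $0$, and $F$ has not increased. It has a label of height
at least $2$ and, by Lemma~\ref{count} applied to the old system, a label of
height $1$. So it is balanced by Lemma~\ref{kelly}. The remaining conditions
follow from the choice of $j$.
\end{proof}

\subsection{Lifting Permutations}

This is the only place where we use that $\Gamma$ contains every automorphism
of a graph. The lemma below is akin to Liebeck's theorem~\cite{Liebeck} that a
graph whose automorphism group is isomorphic to $\Alt(k)$ has order
exponential in $k$. In its proof, the treatment of one fiber at a time follows
the idea of the nice enumerations of Ahlbrandt and Ziegler~\cite{AZ}. The
iterated commutator is a non-abelian form of the alternating sums over
disjoint transpositions used by Graver and Jurkat~\cite{GJ} and by Church and
Ellenberg~\cite{CE}.

\begin{lemma}\label{lift}
Let $s\ge10$ and $k\ge10s^2$. Let $X$ be a colored graph, and let
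$\Delta\le\Aut(X)$ have no orbit longer than $2^s$. Suppose that $\Delta$
permutes disjoint non-empty vertex sets $R_1,\dots,R_k$, called rows, by a
homomorphism $\phi$ onto $\Alt(k)$, and that
$\phi(\Delta_{(R_i)})=\Alt([k]\setminus\{i\})$ for all $i$.
\begin{enumerate}
\item[(i)] If $U\subseteq[k]$ and $|U|\le3k/4$, then the pointwise stabilizer
of the rows indexed by $U$ is mapped onto $\Alt([k]\setminus U)$.
\item[(ii)] Let $g\in\Delta$ preserve $R_1\cup R_2$ and fix $R_i$ pointwise
for $3\le i\le k/4$. Then some automorphism of $X$ agrees with $g$ on
$R_1\cup R_2$, fixes all other rows pointwise, and fixes every vertex that is
fixed by $\Delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
For each vertex $z$, the group $\phi(\Delta_z)$ has index at most
$2^s<\binom ks$. Let $T(z)$ be the set given by (G3). It is the complement of
the longest orbit of $\phi(\Delta_z)$, so $T(fz)=\phi(f)T(z)$ for
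$f\in\Delta$. For $z\in R_i$ we have $T(z)=\{i\}$. Define the \emph{fiber}
$V^T=\{z:T(z)=T\}$, and let $V[U]=\{z:T(z)\subseteq U\}$. Applying (G4) to the
preimage of $\Alt([k]\setminus U)$, we get
\begin{equation}\label{local}
\phi(\Delta_{(V[U])})=\Alt([k]\setminus U)\qquad\mbox{if }|U|\le3k/4.
\end{equation}
This proves (i), and supplies all the auxiliary elements chosen below.

Let $Z=[s^2]$. A \emph{window} is a set $W$ with $Z\subseteq W\subseteq[k]$
and $|W\setminus Z|\le2s$. Write $T'<T$ if the largest element of the
symmetric difference of $T$ and $T'$ lies in $T$. The subsets of $Z$ come
first in this order. Let $A(W,T)$ be the union of the rows indexed by $W$ and
the fibers $V^{T'}$ with $T'\subseteq W$ and $T'<T$.

\claim Let $|T|<s$ and $T\not\subseteq Z$, and let $W$ be a window containing
$U=T\cup Z$. If $f\in\Delta$ fixes $A(U,T)$ pointwise, then some $f'\in\Delta$
fixes $A(W,T)$ pointwise and agrees with $f$ on $V^T$.

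\smallskip\noindent{\it Proof of Claim.}
Choose an interval $J\subseteq Z$ of length $s$ that misses $T$. Let $L$ be
the set of all indices below $J$, and let $t_1,\dots,t_m$ be the elements of
$T$ above $J$. Then $m\ge1$. Choose a set $O=\{o_1,\dots,o_m\}$ of indices
outside $W$. For $I\subseteq[m]$ put
\[
U_I=L\cup\{t_i:i\notin I\}\cup\{o_i:i\in I\}.
\]
Let $\alpha\in\Delta$ fix $V[U_\emptyset]$ pointwise and move $O$ into $J$.
Then $f_0=\alpha^{-1}f\alpha$ agrees with $f$ on $V[U_\emptyset]$. If
$I\ne\emptyset$, every subset of $\phi(\alpha)U_I$ lies in $U$ and precedes
$T$. So $f_0$ is trivial on $V[U_I]$. As $\phi(f_0)$ fixes
$U_\emptyset\cup O$ pointwise, we may multiply $f_0$ by an element trivial on
$V[U_\emptyset\cup O]$ and assume that $\phi(f_0)=1$.

Let $\beta_i\in\Delta$ interchange the indices $t_i,o_i$ and be trivial on
$V[(W\cup O)\setminus\{t_i,o_i\}]$. Define
\[
f_i=f_{i-1}\,\beta_i^{-1}f_{i-1}^{-1}\beta_i,\qquad i\in[m].
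\]
These elements lie in the kernel of $\phi$, so they preserve all fibers. By
induction on $i$:
\begin{enumerate}
\item[(a)] $f_i=f_0$ on $V[U_I]$ for all $I\subseteq\{i+1,\dots,m\}$;
\item[(b)] $f_i$ is trivial on $V^{T'}$ if $T'\subseteq W\cup O$ misses
$\{t_j,o_j\}$ for some $j\le i$.
\end{enumerate}
For (a), note that $\beta_i$ takes $V[U_I]$ to $V[U_{I\cup\{i\}}]$, where
$f_{i-1}$ is trivial. For (b) with $j=i$, note that $\beta_i$ is trivial on
$V^{T'}$. For (b) with $j<i$, note that $f_{i-1}$ is trivial on both $V^{T'}$
and $\beta_iV^{T'}$.

Let $f'=f_m$. By (a), it agrees with $f$ on $V[U_\emptyset]\supseteq V^T$.
Take $z\in A(W,T)$. If $T(z)$ misses some $t_j$, then $f'z=z$ by (b).
Otherwise $T(z)\subseteq U_\emptyset$, because $T(z)$ is a singleton or
precedes $T$. Then $z\in A(U,T)$ and $f'z=fz=z$. This proves the claim.
\smallskip

We now define the required automorphism $\sigma$, keeping the following
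property: for every window $W$, some $g_W\in\Delta$ agrees with $\sigma$
wherever $\sigma$ has been defined in $V[W]$. To start, let $\sigma=g$ on
$V[Z]$ and let $\sigma$ be trivial on the rows not indexed by $Z$. We can take
$g_W=\alpha^{-1}g\alpha$, where $\alpha$ is trivial on $V[Z]$ and moves
$W\setminus Z$ to indices not exceeding $k/4$.

Go through the sets $T\not\subseteq Z$ with $|T|<s$ in increasing order. Put
$U=T\cup Z$ and let $\sigma=g_U$ on $V^T$. For each window $W\supseteq U$,
apply the claim to $f=g_W^{-1}g_U$ and replace $g_W$ by $g_Wf'$. The property
is maintained.

Any two vertices lie in $V[W]$ for some window $W$. So, in the end, $\sigma$
agrees on any two vertices with an element of $\Delta$. Hence it is an
automorphism of $X$ and fixes the vertices fixed by $\Delta$.
\end{proof}

\subsection{Merging Sites}

Throughout this subsection we consider an $r$-tower with $q$ sites, where $r$
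exceeds a sufficiently large absolute constant $r_0$. We will find a number
$h\ge r^{1/16}/2$. For any such $h$ we have $r^\e\le h^{1/10}$, and therefore
\begin{equation}\label{small}
a!\,F^a<(h-1)!/2\qquad\mbox{for all }a\le\sqrt h.
\end{equation}

\begin{lemma}\label{classes}
There are an integer $h\ge r^{1/16}/2$ and a $\Gamma$-invariant family
$\mathcal B$ of at least $q/h^2$ disjoint unions of sites with the following
properties. In each state of $p$, the average total height of a member of
$\mathcal B$ is at least $hr/6$. Each $B\in\mathcal B$ has at most $h\log^4h$
sites, which are partitioned into $k$ rows permuted by $\Gamma_B$, where
$h\le k<2h$. Some normal subgroup $\Delta_B$ of $\Gamma_B$ fixes all sites
outside $B$ pointwise and satisfies the hypotheses of Lemma~\ref{lift} for
these rows, with $s=\lfloor h^{1/4}\rfloor$.
\end{lemma}

\begin{proof}
Let $\Omega_+$ be the union of those orbits of sites in which at least a sixth
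of the labels have height at least $r$. By balance, this does not depend on
the state. It contains at least $q/6$ such labels, so Lemma~\ref{count} gives
$|\Gamma^{\Omega_+}|\ge r^{q/6}/2$.

Take a structure forest for the action on $\Omega$. It has fewer than $2q$
nodes. Suppose that $Y$ has $k$ children. By (G1), the composition factors of
$P_Y$ other than alternating groups of degree at least $r^{1/16}$ have orders
whose product is at most $r^{k/16}$. By (G6), the alternating composition
factors of $\Gamma^{\Omega_+}$ of degree at least $r^{1/16}$ have orders whose
product is at least $r^{q/24}/2$. Write $\nu(P)$ for the number of composition
factors $\Alt(k)$ of a group $P$ with $h\le k<2h$. Then for some power of two
$h\ge r^{1/16}/2$ we have
\begin{equation}\label{many}
\nu(\Gamma^{\Omega_+})\ge\frac q{h\log^3h},
\end{equation}
since otherwise that product would be $2^{O(q)}$. Fix this $h$.

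Call a node $Y$ \emph{active} if $P_Y$ is a giant of degree in $[h,2h)$ and
each child of $Y$ has fewer than $\sqrt h$ sites. Active nodes are pairwise
disjoint. We have
\begin{equation}\label{inactive}
\sum_{Y\ \mathrm{not\ active}}\nu(P_Y)\le4q/h^{3/2}.
\end{equation}
Indeed, the giants in this sum contribute at most $2q/h^{3/2}$, as each
contributing node has at least $h^{3/2}$ sites and node sizes at least double
from level to level. If $P_Y$ has degree $k$ and is not a giant, then (G1)
gives $\nu(P_Y)=0$ for $k\le h^{3/2}$ and
$\nu(P_Y)\le(6+\sqrt k\log k)/h\le k/h^{3/2}$ for larger $k$.

Let $K$ be the normal subgroup of $\Gamma$ that fixes all active nodes. On the
children of an active node it induces a giant or the trivial group. Let
$\Delta$ consist of the elements of $K$ which permute the children of every
active node evenly. This group is normal in $\Gamma$ and contains all local
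groups. Apply (G2) to the active nodes on whose children $\Delta$ acts
non-trivially. Call the union of the nodes belonging to one diagonal a
\emph{class}. As $h>6$, the isomorphisms along a diagonal come from bijections
between the sets of children. Call a union of corresponding children a
\emph{row}. Then $\Gamma$ permutes the classes and the rows. Each class $B$
gives a homomorphism $\phi_B$ from $\Delta$ to the alternating group on its
rows, and these together map $\Delta$ onto the direct product.

Let $K_+$ be the kernel of $K$ on the children of the active nodes in
$\Omega_+$. By (G6) and \eqref{inactive}, both $\nu(\Gamma/K)$ and
$\nu(K_+^{\Omega_+})$ are at most $4q/h^{3/2}$. Also, $\nu(K/K_+)$ is the
number of classes meeting $\Omega_+$. By \eqref{many}, there are at least
$q/(2h\log^3h)$ of them.

Let $\Delta_B$ be the smallest normal subgroup of $\Delta$ on which $\phi_B$
is onto. It is normal in $\Gamma_B$. Let $\Omega_0$ be the set of sites lying
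in no active node. We discard the classes of three kinds.
\begin{itemize}
\item Those with more than $h\log^4h$ sites. There are at most
$q/(h\log^4h)$.
\item Those for which $\Delta_B$ acts non-trivially on the set $\Omega_0$. By
(G5), (G6) and \eqref{inactive}, there are at most
$\nu(\Delta^{\Omega_0})\le4q/h^{3/2}$.
\item Those for which $\Delta_B$ has an orbit on $V(X)$ longer than $2^s$.
Then $\phi_B$ factors through $\Delta^O$ for a $\Delta$-orbit $O$ with
$|O|>2^s$. By Lemma~\ref{few}, summed over these orbits, the number of such
classes is $O(N2^{-s/3})=O(q2^{r^\e-s/3})$.
\end{itemize}
Let $\mathcal B$ consist of the remaining classes that meet $\Omega_+$. It is
$\Gamma$-invariant and has at least $q/h^2$ members. Each $\Gamma$-orbit in
$\mathcal B$ covers an orbit in $\Omega_+$, with at least $h$ sites of the
latter in each class. This gives the bound on the average height.

Let $B\in\mathcal B$. Partition the sites outside $B$ into the children of
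active nodes and the single sites of $\Omega_0$. Let $\Pi$ be the subgroup of
$\Delta$ that fixes each part. It contains $\Delta_B$. For each part $Y$, the
image $\phi_B(\Pi_{(Y)})$ is normal, and it is non-trivial by \eqref{index}
and \eqref{small}. By (G5), $\phi_B$ is onto on the intersection of the groups
$\Pi_{(Y)}$. This intersection is normal in $\Delta$, so it contains
$\Delta_B$. Thus $\Delta_B$ fixes all sites outside $B$ pointwise.

Finally, let $R$ be one of the $k$ rows of $B$. Both $\Delta_B\cap\Delta_R$
and $\Delta_{(R)}$ are normal in $\Delta_R$. Both are mapped onto $\Alt(k-1)$,
the second by \eqref{index} and \eqref{small}. By (G5), so is their
intersection, which is the last hypothesis of Lemma~\ref{lift}.
\end{proof}

We form the \emph{merged system} by making each $B\in\mathcal B$ a single site
and leaving the other sites as they are. A label of $B$ is a choice of labels
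for its old sites. Heights are added, so are the operators $d_u$, and $p$ is
unchanged.

\begin{lemma}\label{merge}
The merged system is balanced and faithful above $b=\lfloor hr/24\rfloor$. Its
parameter $F$ is at most $F'$, where $\log F'=r^\e\log^5h$.
\end{lemma}

\begin{proof}
The unmerged sites keep their local groups, so consider $B\in\mathcal B$. Let
its rows be $R_1,\dots,R_k$, each having $a\le\log^4h$ old sites. Call a
bijection $R_i\to R_j$ \emph{free} if it is induced by some
$\gamma\in\Gamma_B$ which is trivial on a row $R_l$ with $l\notin\{i,j\}$.

\claim If $I\subseteq[k]\setminus\{i,j\}$ and $|I|\le k/3$, then every free
map $R_i\to R_j$ is induced by an element of $\Delta_B$ which is trivial on
the rows indexed by $I$.

\smallskip\noindent{\it Proof of Claim.}
We use Lemma~\ref{lift}(i) three times. After conjugating $\gamma$ by an
element trivial on $R_i\cup R_j$, we may assume that $l\notin I$. After
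composing with an element of $\Delta_B$ that takes $R_j$ to $R_i$ and is
trivial on the rows indexed by $I\cup\{l\}$, we may assume that $i=j$. Now let
$\delta\in\Delta_B$ take $R_i$ to $R_l$ and be trivial on the rows indexed by
$I\cup\gamma I$. Then $\delta^{-1}\gamma^{-1}\delta\gamma$ lies in $\Delta_B$,
agrees with $\gamma$ on $R_i$, and is trivial on the rows indexed by $I$. This
proves the claim.
\smallskip

It follows that compositions of free maps are free. So are their inverses and
their conjugates under $\Gamma_B$, and there is a free map between any two
rows. Let $\Theta$ be the group of all permutations of $B$ which act on every
row by a free map. We show that $\Theta\le\Sigma_B^B$.

The group $\Theta$ is generated by elements $\theta$ supported on two rows,
say $R_1$ and $R_2$. Use the claim to move $R_1$ to $R_k$, then to move $R_2$
as $\theta$ does, and then to move the image of $R_1$ to its place under
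$\theta$. At each step keep the other occupied row and the rows $R_i$,
$3\le i\le k/4$, pointwise fixed. Lemma~\ref{lift}(ii), applied to the product
of these three elements, shows that $\theta\in\Sigma_B^B$.

The pointwise stabilizer of $R_1$ in $\Gamma_B$ induces elements of $\Theta$,
and so do the old local groups of the sites in $R_1$. As $\Theta$ is
transitive on the rows, \eqref{index} for the tower gives
$|\Gamma^B:\Theta|\le a!\,F^a\le F'$. This proves the last assertion.

Next, let $v\ne0$ be a $\Sigma_B$-invariant combination of labels of $B$ of
height $m\ge b$, belonging to at most \emph{two} types. We show that
\begin{equation}\label{two}
d^{m-b}v\ne0.
\end{equation}
Say that two labeled rows are of the same \emph{kind} if a free map takes one
to the other. A $\Theta$-orbit of labels of $B$ is determined by the vector
counting the rows of each kind. The support of $v$ gives at most $2F'$ such
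vectors. Since $\Gamma_B$ permutes the kinds, each vector is a rearrangement
of one of two non-negative integer vectors with sum $k$. Hence every
coordinate takes at most $2\sqrt{2k}+1$ values.

We use the standard halving argument (see, e.g.,~\cite{KLRS}). While at least
two vectors remain, pick a coordinate on which they differ and keep those with
its least frequent value. This singles out one vector by at most $\log(2F')$
coordinates. So some polynomial $f$ in the counts, of degree at most
$e=2\sqrt{2k}\log(2F')$, is non-zero on exactly one $\Theta$-orbit in the
support of $v$. As $v$ is constant on that orbit, $\langle v,f\rangle\ne0$.
But $f$ is a sum of functions of at most $e$ rows each, and $e$ rows have
total height at most $2are\le b$. Now Lemma~\ref{kelly} gives \eqref{two}. In
particular, the merged system is faithful above $b$.

Suppose that it is not balanced. By Lemma~\ref{kelly}, some state $x$ in $p$
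has all its height $H\ge hr/6$ in one site, which must be some
$B\in\mathcal B$. Apply \eqref{two} to the part of $p$ that agrees with $x$
outside $B$. For $i=0,1,2$, it shows that $d_B^ip$ contains a state with
height $H-i$ at $B$. Since $d_B^ip=(d_B-\widehat d\,)^ip$, and the latter
operator does not act on $B$, the same is true of $p$. So the largest height
of a label takes three different values on the states in $p$. This is
impossible, as these states lie in two orbits.
\end{proof}

\begin{lemma}\label{none}
There is no $r$-tower with $r>r_0$.
\end{lemma}

\begin{proof}
Given one, form the merged system and fix a state in $p$. The heights of the
members of $\mathcal B$ are less than $2rh\log^4h\le h^{18}$, and their
average is at least $hr/6$. So some height $M\ge hr/12$ is taken by at least
$qh^{-40}\ge N2^{-\mu}$ of them, where $\mu=r^\e+40\log h$. Put
$r'=\lceil\sqrt h\,\rceil r$. As $h$ is large,
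\[
(2\mu+4)r'\le M\quad\mbox{and}\quad\max(\mu,\ r^\e\log^5h)\le(r')^\e.
\]
Lemmas~\ref{merge} and~\ref{window} give an $r'$-tower whose total height is
at most that of the original one. We can repeat this forever. But $r'>r$, and
an $r$-tower has total height at least $r$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let the sites be the single vertices of $X$, and let the labels be the tags of
height at most $\sum_z|x_z|$. Let $w(\tau)>0$ be the sum of the coefficients
of $d^{|\tau|}\tau/|\tau|!$. In the basis $\tau/w(\tau)$, the operator $d$ has
the normalization required of a system. Put
$p=\sum_{\gamma\in\Aut(X)}\gamma(x-y)$. This is non-zero because $x$ and $y$
are inequivalent, and $\widehat d\,p=0$ because their decks are equal.

The system is balanced by Lemma~\ref{kelly}. It has $F=1$. It is faithful
above $0$, since a site has at most one label of each type. So (i) follows
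from Lemma~\ref{count}. If (ii) fails for a large $M$, then
Lemma~\ref{window} with $\mu=M^{1/400}$ and $r=\lceil\sqrt M\,\rceil$ gives an
$r$-tower, contrary to Lemma~\ref{none}.
\end{proof}

\section{Graphs with Endvertices}\label{ends}

\begin{theorem}\label{endthm}
There are constants $c,C>0$ such that the following holds. Let $G$ be a
connected graph of order $n$ which is not a tree. If the core of $G$ has at
most $cn$ vertices, or some limb has size at least $\log^Cn$, then $G$ is
endvertex-reconstructible.
\end{theorem}

Together with the theorem of Harary and Palmer~\cite{HP} on trees, this shows
that every connected graph with at least $(1-c)n$ endvertices is
endvertex-reconstructible.

We use rooted trees as tags, with the size as the height, and with $dT$ the
sum of the trees obtained by deleting a leaf other than the root. The case of
a single limb needs the rooted form of the Harary--Palmer theorem, which we
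prove for completeness.

\begin{lemma}\label{rooted}
If $T,T'$ are rooted trees of size $m\ge1$ and $dT=dT'$, then $T\cong T'$.
\end{lemma}

\begin{proof}
This is clear for $m\le2$, so let $m\ge3$. The root of $T$ has one child if
and only if the same holds in every term of $dT$. If both roots have one
child, delete them and use induction. Otherwise, regard the branches at the
root as tags on an edgeless graph of order $m$, the unused vertices getting an
empty branch of height $0$. The two taggings have the same deck. If they were
inequivalent, Theorem~\ref{main}(i) would give them the same multiset of tags,
which on an edgeless graph makes them equivalent.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{endthm}]
Suppose that $G'\not\cong G$ has the same endvertex deck. Deleting an
endvertex changes neither connectivity nor the core. So $G$ and $G'$ are given
by inequivalent taggings of the same core $X$, with the same deck. The total
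height $n-|V(X)|$ is at least $3$ if $c$ is small and $C$ is large.

Each of the two graphs has just one non-trivial limb if and only if all its
endvertex cards do. In that case the two limbs are rooted in the same orbit of
$\Aut(X)$ and are isomorphic by Lemma~\ref{rooted}, so $G\cong G'$. Otherwise
Theorem~\ref{main} applies. It gives $n=O(|V(X)|)$ and bounds the size of
every limb by $\max(M_0,\log^{400}n)$. For suitable $c$ and $C$, this
contradicts the hypothesis.
\end{proof}

\remark The bound on the limbs cannot be lowered to $o(\log n/\log\log n)$.
The example uses a device for selecting even permutations, of the kind found
in the work of N\'ydl~\cite{Nydl} and Ivanov~\cite{Ivanov}. Take vertices
$z_1,\dots,z_k$, where $k\ge4$. For each $\pi\in\Alt(k)$ add a vertex joined
to $z_{\pi(i)}$ by a new path of length $i+1$, for all $i\in[k]$. The
automorphisms of this graph induce exactly the even permutations of the $z_i$.
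Attach $0,1,\dots,k-1$ endvertices to the $z_i$, once in an even order and once
in an odd order. The two graphs have order $O(k^2k!)$ and are not isomorphic.
Deleting an endvertex leaves two of the $z_i$ with equally many endvertices,
so the endvertex decks are equal.

\section{Sparse Graphs}\label{sparse}

\begin{theorem}\label{sparsethm}
There is a constant $C$ such that every graph of order $n\ge3$ with at most
$n+n/\log^Cn$ edges is reconstructible.
\end{theorem}

\begin{proof}
Let $G$ be such a graph, with $n+\rho$ edges, and suppose that $G'\not\cong G$
has the same deck. The two graphs have the same degree sequence
(see~\cite{BH}). Disconnected graphs, trees and unicyclic graphs are
reconstructible~\cite{Kelly,Manvel}, so both graphs are connected and
$\rho\ge1$. In particular, $n$ is large if $C$ is. By Theorem~\ref{endthm},
all limbs of $G$ and $G'$ have size at most $L=\lceil\log^{C_1}n\rceil$, for
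an absolute constant $C_1$.

The core $X$ of $G$ has at most $2\rho$ vertices of degree at least $3$, and
their degrees add up to at most $6\rho$. They divide $X$ into at most $3\rho$
paths and cycles. An automorphism of $X$ is determined by its action on the
ends of edges at these vertices, so $|\Aut(X)|\le(6\rho)!$. Let $G$ have $a$
non-trivial limbs. If $a\ge3$, then the endvertex cards show that $G'$ has at
least two, and Theorem~\ref{main}(i) gives $2^a\le2(6\rho)!$. In any case,
$a=O(\rho\log n)$.

Next, suppose that $X$ contains a path of $2L+3$ vertices which all have
degree $2$ in $G$. Let $z$ be its middle vertex, with neighbors $z_1,z_2$. We
may write $G'$ as $G-z$ together with a new vertex $z'$ of degree $2$. The
graph $G-z$ has two more endvertices than $G'$, so both neighbors of $z'$ are
endvertices of $G-z$. If $z_i$ is not one of them, then the half of the path
ending at $z_i$ puts $L+1$ vertices into a limb of $G'$. So $z'$ is adjacent
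to $z_1$ and $z_2$, and $G'\cong G$, a contradiction.

Thus there is no such path, and
\[
n\le(2\rho+a)+(3\rho+a)(2L+2)+aL=O(\rho\log^{C_1+1}n).
\]
This contradicts $\rho\le n/\log^Cn$ if $C$ is large enough.
\end{proof}

\section{Graphs with Modules}\label{modules}

A graph is \emph{prime} if it has no proper module with more than one vertex.
If a graph and its complement are both connected, then its maximal proper
modules partition the vertex set. Contracting them gives a prime graph, the
\emph{skeleton}.

We need the following known facts about two such graphs $G,G'$ with the same
deck. If $G$ is not prime, then neither is $G'$ (Ille~\cite{Ille}), and the two
graphs have the same skeleton $X$. The cards with skeleton $X$ are exactly
those in which the deleted vertex lies in a maximal proper module with at
least two vertices~\cite[Section~3]{BGW}. If there is only one such module and
it has at least three vertices, then the graph is
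reconstructible~\cite[Theorem~4.1]{BGW}.

\begin{theorem}\label{modthm}
There are constants $c,C>0$ such that a graph of order $n\ge3$ is
reconstructible if it has a proper module with at least $\log^Cn$ vertices, or
if its vertex set can be partitioned into at most $cn$ proper modules.
\end{theorem}

\begin{proof}
Let $G$ be such a graph and let $G'\not\cong G$ have the same deck. Both graphs
and their complements are connected, since otherwise they are reconstructible.
Let $X$ be the common skeleton. Use non-empty graphs $J$ as tags, with height
$|V(J)|-1$, and with $dJ$ the sum of the cards of $J$ if $|V(J)|\ge2$. By the
facts above, $G$ and $G'$ are inequivalent taggings of $X$ with the same deck,
and each has at least two tags of positive height. Theorem~\ref{main} gives
$n=O(|V(X)|)$ and bounds the order of every maximal proper module by
$1+\max(M_0,\log^{400}n)$. Every proper module lies in a maximal one, so this
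contradicts the hypothesis for suitable $c$ and $C$.
\end{proof}

In particular, a graph whose vertices have at most $cn$ distinct neighborhoods
is reconstructible.

We have not tried to optimize the exponents, and we do not know whether
$\log^Cn$ can be replaced by $O(\log n)$ in Theorem~\ref{endthm}. Nor have we
been able to extend Theorem~\ref{sparsethm} to graphs with $(1+c)n$ edges. The
obstacle is the long paths of vertices of degree $2$ in the core. Deleting a
vertex from such a path changes the core, so Theorem~\ref{main} bounds their
maximum length only indirectly and says nothing more about their average
length.

\end{document}
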